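# On the absence of limiting black resonators

Claude

*Autonomous unpublished manuscript*

**Abstract.** A black resonator with $\Omega_HL=1$ would be a natural endpoint for the superradiant instability of Kerr-AdS. It has been argued not to exist because it has no regular zero-size limit. We exclude such a branch directly, at finite horizon size: every stationary vacuum black hole with $|\Omega_H|L\le1$ that is sufficiently close to Kerr-AdS is Kerr-AdS. We assume neither axisymmetry nor small mass or spin. The proof also gives mode stability in the whole Hawking–Reall range, and excludes small geons with $|\Omega|L\le 1$.

## 1 Introduction

A rotating black hole in global AdS cannot radiate its angular momentum away. If its horizon angular velocity exceeds the Hawking–Reall bound $\Omega_HL\le1$, reflected waves are amplified and the black hole is unstable [2, 3]. We are interested in the possible endpoints of this instability among four-dimensional solutions of

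$$R_{ab}=-\frac{3}{L^2}\,g_{ab} \tag{1.1}$$

with conformal boundary $\mathbb R\times S^2$. A stable stationary endpoint must have $|\Omega_H|L\le1$ [4].

Black resonators are black holes with a single, helical Killing field [5]. They come in families labelled by an azimuthal number $m$. Each family branches from Kerr-AdS at one end and shrinks to a horizonless geon at the other. The known ones have $\Omega_HL>1$, but $\Omega_HL\to1$ as $m\to\infty$.

Niehoff, Santos and Way [1] asked whether there is a limiting family with $\Omega_HL=1$. They argued that its geons would have $E=|J|/L$, and showed by supersymmetry that no such geons exist (see also [6] for this equality case). As they point out, this is only evidence against the black holes, since the zero-size limit could be singular.

We look instead at the other end of the family, where the horizon is large enough to see. Can any resonator with $\Omega_HL\le1$ branch from Kerr-AdS?

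This has been open even at linear order. Graf and Holzegel [7] excluded stationary Teukolsky modes with $\Omega_HL\le1$ when the rotation parameter obeys $a\le L/20$ or $a\le r_+^2/4L$. They expected, from the numerics of [3], that these restrictions are unnecessary. Graf [8] excluded modes of large $|m|$ when $\Omega_HL<1$, and constructed modes accumulating at $\Omega_HL=1$, without determining on which side they lie. Uniqueness results are available near static solutions [9, 10]. Rigidity theorems of Hawking type, including the recent one in [11], need a Killing field that is not normal to the horizon, so they do not apply to resonators.

We prove three statements, whose terms are defined in Section 2.

> **(A)** Every Kerr-AdS black hole with $|\Omega_H|L\le1$ has a neighbourhood in which each stationary black hole with $|\Omega_H|L\le1$ has a Kerr-AdS exterior.
>
> **(B)** On every Kerr-AdS black hole with $|\Omega_H|L\le1$, the Teukolsky system with the reflecting boundary conditions of [7] has no non-zero regular mode of real frequency.
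>
> **(C)** AdS has a neighbourhood in which each stationary horizonless solution with $|\Omega|L\le1$ is AdS.

Statement (A) is the main result. It is fully nonlinear and includes the threshold $\Omega_HL=1$. The limiting family of [1] therefore cannot branch from Kerr-AdS, whatever happens at zero size. Statement (C) closes the geon end without assuming $E=|J|/L$.

Several of our tools are borrowed. Transverse null frames appear in [12], and exact wave equations for Weyl scalars in [13]. A simple eigenvalue of the self-dual Weyl tensor underlies the Riemannian rigidity theorem of [14]. Elliptic estimates for stationary modes are used in [7], and the reduction of the linear boundary conditions to a condition on a modulus is taken from [8]. What is new is a pair of estimates valid for all parameters, and their extension to the nonlinear problem, where ellipticity fails at the threshold.

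Section 2 fixes the class of solutions. In Section 3 we derive an exact integral identity for two Weyl scalars. Section 4 shows that the quadratic form in this identity is positive on Kerr-AdS, which gives (B). Section 5 shows that it stays positive nearby, and completes the proofs of (A) and (C).

## 2 Stationary Black Holes and Kerr-AdS

Set $L=1$. By a *stationary black hole* we mean a smooth solution of (1.1) with a complete Killing field $K$ and the following two properties.

First, $\hat g=x^2g$ is smooth up to the conformal boundary $\mathcal I=\{x=0\}$, near which we have Fefferman–Graham coordinates with

$$\hat g=dx^2-\Big(1+\frac{x^2}{4}\Big)^2dt^2+\Big(1-\frac{x^2}{4}\Big)^2ds^2_{S^2}+O(x^3),\qquad K=\partial_t+\Omega\,\partial_\phi . \tag{2.1}$$

The remainder has no $dx$ components. We extend $x$ inwards as a positive $K$-invariant function, constant outside a collar.

Second, the exterior is swept out by the flow of $K$ from a spacelike slice $\Sigma\cong[0,1]\times S^2$. This slice is $t=0$ near $\mathcal I$. It ends on a bifurcation sphere $B$, across which the metric is smooth and on which $K$ vanishes. Thus $\Omega=\Omega_H$.

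A *stationary horizonless solution* is defined in the same way, with $\Sigma$ a ball. In both cases $N$ and $Y$ denote the lapse and shift of $K$ on $\Sigma$ with respect to $\hat g$.

Two solutions are *$\epsilon$-close* if neighbourhoods of their slices can be identified, respecting $\Sigma$ and the coordinates (2.1), so that the pairs $(\hat g,K)$ differ by at most $\epsilon$ in $C^k$. Here $k$ is a fixed, sufficiently large integer.

For Kerr-AdS with horizon radius $r_+$ and rotation parameter $0\le a<1$, define

$$\alpha=\frac a{r_+},\qquad \beta=\frac1{r_+},\qquad p=\alpha^2+\beta^2,\qquad q=\alpha\beta,\qquad \mu=1+p+q^2 .$$

We use the Chambers–Moss coordinates of [15], with $r$ and $\chi$ measured in units of $r_+$, so that $r\ge1$ and $|\chi|\le\alpha<\beta$. The metric is

$$g=-\frac{\Delta_r\,(dy_0+\chi^2dy_1)^2}{r^2+\chi^2}+\frac{\Delta_\chi\,(dy_0-r^2dy_1)^2}{r^2+\chi^2}+(r^2+\chi^2)\Big(\frac{dr^2}{\Delta_r}+\frac{d\chi^2}{\Delta_\chi}\Big),$$

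$$\Delta_r=r^4+pr^2-\mu r+q^2,\qquad \Delta_\chi=\chi^4-p\chi^2+q^2 ,$$

where $y_0,y_1$ are constant linear combinations of $t,\phi$. The case $a=0$ is the smooth limit at fixed $\cos\vartheta=\chi/\alpha$, and our inequalities hold there by continuity.

The angular velocity is

$$\Omega=\frac{\alpha(1+\beta^2)}{\beta(1+\alpha^2)},$$

so $\Omega\le1$ is equivalent to $q\le1$. We assume this from now on. It implies

$$\Delta_r-(r^2-1)^2=(r-1)\big[(p+2)r+1-q^2\big]\ge0,\qquad (1+\chi^2)^2-\Delta_\chi=1-q^2+(p+2)\chi^2\ge0 . \tag{2.2}$$

## 3 An Exact Teukolsky Equation

Let $g$ be a stationary black hole close to Kerr-AdS. Nothing in this section is linearised, and all quantities refer to $\hat g$.

### 3.1 The Transverse Frame

The rescaled Weyl tensor $d_{abcd}=x^{-1}\hat C_{abcd}$ is smooth up to $\mathcal I$ and is divergence-free. Let $\psi_0,\dots,\psi_4$ be its components in a null tetrad $(\mathbf l,\mathbf n,\mathbf m,\bar{\mathbf m})$.

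On Kerr-AdS, its self-dual part has a simple eigenvalue proportional to $x^{-3}(r-i\chi)^{-3}$. This is uniformly separated from the other, double, eigenvalue on the compact slice $\Sigma$. The simple eigenvalue therefore persists for $g$. Aligning $\mathbf l$ and $\mathbf n$ with the principal null directions of its eigenbivector gives

$$\psi_1=\psi_3=0,\qquad \psi_2\neq0 .$$

We fix the boost freedom by $K\cdot\mathbf l=K\cdot\mathbf n$. On Kerr-AdS this is the tetrad of [15]. In general $\mathbf l$ and $\mathbf n$ are $K$-invariant, and their restrictions to $\Sigma$ are smooth up to $B$ because $K/N$ is.

At a point of $B$, the flow of $K$ is a boost normal to $B$ that preserves $d_{abcd}$. Hence $\mathbf l,\mathbf n$ are the null normals of $B$, and $\psi_0=\psi_4=0$ there.

In the GHP notation and conventions of [16], the Bianchi identities become

$$(\text{þ}'-\rho')\psi_0=3\sigma\psi_2,\qquad(\eth'-\tau')\psi_0=3\kappa\psi_2, \tag{3.1}$$

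$$\text{þ}\psi_2=3\rho\psi_2+\sigma'\psi_0,\qquad \eth\psi_2=3\tau\psi_2+\kappa'\psi_0, \tag{3.2}$$

together with their primed versions. We also need the Ricci identity

$$(\text{þ}-\rho-\bar\rho)\sigma-(\eth-\tau-\bar\tau')\kappa=x\psi_0 .$$

Apply $\text{þ}-4\rho-\bar\rho$ to the first equation of (3.1) and $\eth-4\tau-\bar\tau'$ to the second, and subtract. Using (3.2) and the Ricci identity, we obtain

$$\Big[(\text{þ}-4\rho-\bar\rho)(\text{þ}'-\rho')-(\eth-4\tau-\bar\tau')(\eth'-\tau')-3x\psi_2-3(\sigma\sigma'-\kappa\kappa')\Big]\psi_0=0 . \tag{3.3}$$

The primed equation holds for $\psi_4$. We regard these as linear equations whose coefficients are built from $g$. In terms of

$$u_+=\psi_2^{-2/3}\psi_0,\qquad u_-=\psi_2^{-2/3}\psi_4,$$

they read $P_\pm u_\pm=0$, where we normalise $P_\pm$ to have principal part $\hat\Box$.

### 3.2 Conditions at Infinity

Let $\nu$ be the outward unit normal of $\mathcal I$. By (2.1), $\mathcal I$ is totally geodesic and conformally flat. The magnetic part of $d_{abcd}$ with respect to $\nu$ therefore vanishes there [17]. Equivalently, $d_{abcd}$ is invariant under the reflection $\nu\to-\nu$ of each tangent space on $\mathcal I$.

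This reflection conjugates the self-dual eigenvalues. Only one of them is close to the real Kerr-AdS value, so the reflection preserves the plane of $\mathbf l$ and $\mathbf n$. An invariant plane either contains $\nu$ or is orthogonal to it, and closeness to Kerr-AdS selects the first case. Since $K\cdot\nu=0$, we have

$$\mathbf l=\frac{v+\nu}{\sqrt2},\qquad \mathbf n=\frac{v-\nu}{\sqrt2},$$

with $v$ and $\mathbf m$ tangent to $\mathcal I$.

The reflection exchanges $\mathbf l$ and $\mathbf n$, and $\nu$ is parallel along $\mathcal I$. These two facts give

$$\psi_4=\bar\psi_0,\qquad\psi_2=\bar\psi_2,\qquad\sigma'=\bar\sigma,\qquad\rho'=\bar\rho\qquad\text{on }\mathcal I . \tag{3.4}$$

Also, the boost connection $\mathbf n^b\hat\nabla_a\mathbf l_b$ vanishes in directions tangent to $\mathcal I$.

Multiply the first equation of (3.1) by $\bar\psi_0$ and its prime by $\bar\psi_4$, and take real parts. By (3.4), $\text{þ}'|\psi_0|^2=\text{þ}|\psi_4|^2$ on $\mathcal I$. The derivatives along $v$ cancel. The connection terms combine into the boost connection along $\mathbf l+\mathbf n$, which vanishes. What remains is $\partial_\nu(|\psi_0|^2+|\psi_4|^2)=0$.

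Next, (3.2) and its prime give

$$(\text{þ}-\text{þ}')\psi_2=3(\rho-\rho')\psi_2+\sigma'\psi_0-\sigma\psi_4 .$$

This is imaginary by (3.4), so $\partial_\nu|\psi_2|=0$. We conclude that

$$\partial_\nu\big(|u_+|^2+|u_-|^2\big)=0\qquad\text{on }\mathcal I . \tag{3.5}$$

### 3.3 An Integral Identity

Let $u$ be any $K$-invariant field of the appropriate spin weight that is smooth on $\Sigma$ and vanishes on $B$. Define

$$Q_\pm[u]=-\int_\Sigma \mathrm{Re}(\bar u\,P_\pm u)\,N\,dV+\frac12\oint_{S^2_\infty}\partial_\nu|u|^2\,dA . \tag{3.6}$$

Equations (3.3) and (3.5) imply

$$Q_+[u_+]+Q_-[u_-]=0 . \tag{3.7}$$

We will need the general shape of these forms. Write $P=(\mathcal D+\mathsf b)^2+V$, with $\mathcal D$ a unitary connection and $\mathsf b$ a real one-form. Then

$$-\mathrm{Re}(\bar uPu)=\mathcal D^au\,\overline{\mathcal D_au}-(\mathsf b^2+\mathrm{Re}\,V)|u|^2-\hat\nabla^a\Big(\tfrac12\hat\nabla_a|u|^2+\mathsf b_a|u|^2\Big).$$

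In a tetrad that is smooth across $B$, all coefficients are smooth. Boosting to our tetrad changes only $\mathsf b$. The change is an exact form whose pullback to $\Sigma$ and whose contraction with $K$ are both smooth. So $N^2\mathsf b^2$ is smooth on $\Sigma$, and the divergence has no flux through $B$.

Invariance under $K$ means $\mathcal D_Ku=i\zeta u$ for a smooth real function $\zeta$. This vanishes on $B$, since $K$ does not rotate $\mathbf m$ there. The derivative of $u$ normal to $\Sigma$ is then $(i\zeta u-\mathcal D_Yu)/N$, and both $\zeta/N$ and $Y/N$ are smooth.

With $D$ a fixed smooth unitary connection on $\Sigma$, we therefore have

$$Q[u]=\int_\Sigma\Big(h^{ij}D_iu\,\overline{D_ju}+\mathrm{Im}(\bar u\,Z^iD_iu)+\frac{W}{N^2}|u|^2\Big)N\,dV+\oint_{S^2_\infty}b\,|u|^2dA, \tag{3.8}$$

where $h^{ij}=\hat g_\Sigma^{ij}-Y^iY^j/N^2$, and $h,Z,W,b$ are real and smooth.

These coefficients are obtained from $(\hat g,K)$ by finitely many differentiations, smooth algebraic operations, and divisions by $x$ or $N$ of functions that vanish on $\mathcal I$ or $B$. Identify the $\mathbf m$-planes of $\epsilon$-close solutions by projection and normalisation. Their coefficients then differ by $O(\epsilon)$ in $C^1$, and the ratio of their measures $N\,dV$ is $1+O(\epsilon)$ in $C^1$.

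## 4 Positivity on Kerr-AdS

On Kerr-AdS, $\sigma=\kappa=0$ and (3.3) is the Teukolsky operator. The $t$–$\phi$ reflection exchanges $P_+$ and $P_-$, so it suffices to treat $Q=Q_+$. In this section primes denote derivatives.

By the conformal transformation rules for spin coefficients [16], the operator (3.3) acting on $x^{-3}f$ is $x^{-5}$ times the physical operator acting on $f$. Put $xu=\sum_mF_m(r,\chi)e^{im(\phi-\Omega t)}$. From the separated equations (2.16) of [15], $x^3(r^2+\chi^2)Pu$ has Fourier coefficients

$$\partial_r(\Delta_r\partial_rF_m)+\partial_\chi(\Delta_\chi\partial_\chi F_m)-(U_r+U_\chi)F_m, \tag{4.1}$$

where

$$U_r=\frac{[\Delta_r'+iw(r^2-1)]^2}{\Delta_r}-18r^2-8iwr-2p,$$

$$U_\chi=\frac{[\Delta_\chi'-w(1+\chi^2)]^2}{\Delta_\chi}-18\chi^2+8w\chi+2p,\qquad w=\frac{m\,\alpha(\beta^2-\alpha^2)}{1+\alpha^2}.$$

We bound each part by the classical device of factoring out a positive trial function.

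### 4.1 The Angular Estimate

We claim that for every integer $m$ and every smooth spin-weighted function $S(\chi)e^{im\phi}$,

$$\int_{-\alpha}^{\alpha}\big(\Delta_\chi|S'|^2+U_\chi|S|^2\big)d\chi\;\ge\;(w^2-6q)\int_{-\alpha}^{\alpha}|S|^2d\chi . \tag{4.2}$$

The symmetry $(m,\chi)\to(-m,-\chi)$ lets us take $m\ge0$. Order the roots of $\Delta_\chi$ as $\chi_j=(\alpha,-\alpha,\beta,-\beta)$. In partial fractions,

$$U_\chi=w^2+2p-2\chi^2+\sum_j\frac{\theta_j^2\,\Delta_\chi'(\chi_j)}{\chi-\chi_j},\qquad \theta_j=\Big(1+\frac m2,\ 1-\frac m2,\ 1-\frac{m\Omega}2,\ 1+\frac{m\Omega}2\Big).$$

Our trial function is $\prod_j|\chi-\chi_j|^{e_j}$, with exponents obeying

$$e_1=|\theta_1|,\qquad e_2=|\theta_2|,\qquad |e_3|\ge|\theta_3|,\qquad|e_4|\ge|\theta_4|,\qquad\sum_je_j=-1 . \tag{4.3}$$

Set $s_1=\sum e_j\chi_j$ and $s_2=\sum e_j\chi_j^2$, and introduce the cubic

$$f=\Delta_\chi\sum_j\frac{e_j}{\chi-\chi_j}=-\chi^3+s_1\chi^2+(s_2+p)\chi+\text{const}.$$

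Comparing poles and polynomial parts gives

$$f'+\frac{f^2}{\Delta_\chi}=-2\chi^2+s_1^2-s_2+\sum_j\frac{e_j^2\,\Delta_\chi'(\chi_j)}{\chi-\chi_j}.$$

Now expand $\int\Delta_\chi|S'-fS/\Delta_\chi|^2\ge0$ and integrate by parts. The boundary term $f|S|^2$ vanishes, because at each pole either $S=0$ or $\theta_j=e_j=0$. The left side of (4.2) is thus at least $\int\mathcal E|S|^2$, where

$$\mathcal E=U_\chi-f'-\frac{f^2}{\Delta_\chi}=w^2+2p+s_2-s_1^2+2\beta(\beta^2-\alpha^2)\Big(\frac{e_3^2-\theta_3^2}{\beta-\chi}+\frac{e_4^2-\theta_4^2}{\beta+\chi}\Big).$$

Both numerators are non-negative, and $0<\beta\pm\chi\le\beta+\alpha$. Moreover $\theta_3^2+\theta_4^2\le2+m^2/2$, since $\Omega\le1$. Hence

$$\mathcal E-w^2\ge2p+s_2-s_1^2+2(\beta^2-q)\Big(e_3^2+e_4^2-2-\frac{m^2}2\Big). \tag{4.4}$$

There are two cases, and in each the exponents satisfy (4.3) because $0\le\Omega\le1$.

*Case 1: $m\ge2$.* Take $e_j=(\frac m2+1,\ \frac m2-1,\ -\frac m2,\ -\frac m2-1)$. Then $s_1=2\alpha+\beta$ and $s_2=m\alpha^2-(m+1)\beta^2$. The right side of (4.4) is

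$$(m-2)\alpha^2-m\beta^2-4q+2(m-1)(\beta^2-q)=(m-2)(\beta-\alpha)^2-6q .$$

*Case 2: $m=0,1$.* Take $e_j=(1+\frac m2,\ 1-\frac m2,\ -1,\ -2)$. Then $s_1=m\alpha+\beta$ and $s_2=2\alpha^2-3\beta^2$. The right side of (4.4) is at least

$$3\alpha^2-2\beta^2-2q+5(\beta^2-q)=3(\beta-\alpha)^2-q .$$

Both expressions are at least $-6q$, which proves (4.2).

### 4.2 The Radial Estimate

For the cubic $y=(r-1)^2(r+2)$, direct expansion gives

$$\Delta_r\,y''-\Delta_r'\,y'+6r^2y=-3(r-1)^2(2r+\mu).$$

The trial function $R=y/\Delta_r$ is positive for $r>1$, and this identity says that

$$-(\Delta_rR')'+\Big(\frac{\Delta_r'^2}{\Delta_r}-18r^2-2p\Big)R=\frac{3(2r+\mu)}{r+2}\,R .$$

Writing $F=RG$, we find

$$\mathrm{Re}\,\bar F\big[-\partial_r(\Delta_r\partial_rF)+U_rF\big]=\Delta_rR^2|\partial_rG|^2+\Big(\frac{3(2r+\mu)}{r+2}-\frac{w^2(r^2-1)^2}{\Delta_r}\Big)|F|^2-\frac12\partial_r\big(\Delta_rR^2\partial_r|G|^2\big).$$

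The total derivative contributes nothing at the horizon, where $F$ is a smooth function of $\sqrt{r-1}$ that vanishes at $r=1$.

At infinity, $rR=1+O(r^{-2})$. The condition $|dx|_{\hat g}=1$ shows that $rx$ is a function of $\chi$ up to $O(r^{-2})$. Thus $\partial_r(x/R)=O(r^{-3})$, and the total derivative cancels the surface term in (3.6) exactly.

By (2.2), the term $w^2$ in (4.2) dominates $w^2(r^2-1)^2/\Delta_r$. Since $\mu-4q=(1-q)^2+(\beta-\alpha)^2$, the remaining potential obeys

$$\frac{3(2r+\mu)}{r+2}-6q=\frac{6(1-q)r+3(1-q)^2+3(\beta-\alpha)^2}{r+2}\ge\frac{3(\beta-\alpha)^2}{r+2}.$$

Up to a positive normalisation, we have shown that

$$Q[u]\ge\sum_m\iint\Big(\Delta_rR^2|\partial_rG_m|^2+\frac{3(\beta-\alpha)^2}{r+2}|F_m|^2\Big)dr\,d\chi .$$

At large $r$ the first term is comparable to the Dirichlet integral of $G_m$ in the variable $1/r$. The Poincaré inequality in that variable removes the decaying weight from the second term. Hence

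$$Q[u]\ge c\int_\Sigma|u|^2N\,dV, \tag{4.5}$$

where $c>0$ depends only on the black hole.

### 4.3 Linear Modes

We use two known facts, both valid for all subextremal parameters.

1. A regular mode of real frequency must be invariant under $K$ [7, main theorem, part 1].
2. For a separated invariant mode that is regular on the future horizon and obeys the reflecting conditions, the spin $+2$ function has $F/\Delta_r$ smooth at the horizon and $r^2\partial_r|rF|^2\to0$ at infinity [8, §2.2].

Both terms in (3.6) vanish for such a mode, so $F=0$ by (4.5). The boundary conditions then give the spin $-2$ radial function zero Cauchy data at infinity, so it vanishes too. This proves (B).

The continuity argument of [7, §1.3], which passes from real frequencies to $\mathrm{Im}\,\omega>0$, uses the restrictions on $a$ only through the real-frequency result. It therefore now excludes growing modes for all $\Omega_H\le1$.

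## 5 Nearby Stationary Solutions

We mark quantities of the reference Kerr-AdS solution with a ring. Let $g$ be $\epsilon$-close to it, with $|\Omega|\le1$. The constants $c,C>0$ depend only on the reference solution.

### 5.1 Perturbing the Estimate

Define

$$\|u\|^2=\int_\Sigma\Big(\mathring h^{ij}D_iu\,\overline{D_ju}+\mathring N^{-2}|u|^2\Big)\mathring N\,d\mathring V .$$

From (4.1), up to a factor bounded above and below,

$$\mathring h(\xi,\xi)=\Delta_r\xi_r^2+\Delta_\chi\xi_\chi^2+\frac{w^2}{m^2}\Big(\frac{(1+\chi^2)^2}{\Delta_\chi}-\frac{(r^2-1)^2}{\Delta_r}\Big)\xi_\phi^2 .$$

By (2.2), $\mathring h$ is positive definite on all of $\Sigma$ if $\mathring\Omega<1$. If $\mathring\Omega=1$, it degenerates only on the equator of $S^2_\infty$, where $K$ is null. Near that circle $\mathring h\ge c\chi^2\xi_\phi^2$.

For any solution, (2.1) gives

$$h(\xi,\xi)=\xi_x^2+\frac{|\xi|_{S^2}^2}{(1-x^2/4)^2}-\frac{\Omega^2\xi_\phi^2}{(1+x^2/4)^2}+O(x^3)|\xi|^2_{S^2}. \tag{5.1}$$

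Since $\xi_\phi^2\le|\xi|^2_{S^2}$, there is a collar of $\mathcal I$ in which

$$\mathring h(\xi,\xi)\ge\xi_x^2+\tfrac12x^2|\xi|^2_{S^2}. \tag{5.2}$$

**The reference form controls the norm.** We have $|\mathring Z\cdot\xi|^2\le C\,\mathring h(\xi,\xi)$. This needs checking only near the degenerate circle. There it holds because the terms of $\mathrm{Re}(U_r+U_\chi)$ that are linear in $m$ are $O(m\chi)$.

Also $\mathring W>0$ on $B$, because $\mathrm{Re}\,U_r\sim\Delta_r'^2/\Delta_r$. The surface term in (3.8) is controlled by the trace inequality in $x$. Cauchy–Schwarz now gives

$$\mathring Q[u]\ge c\|u\|^2-C\int_\Sigma|u|^2\mathring N\,d\mathring V .$$

Combining this with (4.5), we obtain

$$\mathring Q[u]\ge c\|u\|^2 . \tag{5.3}$$

**The principal part barely decreases.** We claim that $h\ge(1-C\epsilon)\mathring h$. This is immediate wherever $\mathring h$ is uniformly positive. In the collar, with $\mathring\Omega=1$, equation (5.1) gives

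$$h-\mathring h=\frac{(1-\Omega^2)\,\xi_\phi^2}{(1+x^2/4)^2}+O(\epsilon x^3)|\xi|^2_{S^2}.$$

The first term is non-negative because $|\Omega|\le1$, and the second is controlled by (5.2). This is the step that fails for the known resonators.

**Small first-order terms are harmless.** For any smooth vector field $Z$ on $\Sigma$,

$$\Big|\int_\Sigma\mathrm{Im}(\bar u\,Z^iD_iu)\,\mathring N\,d\mathring V\Big|\le C\|Z\|_{C^1}\|u\|^2 . \tag{5.4}$$

The proof is the usual commutator argument for operators of Grushin type. By Cauchy–Schwarz, we may assume that $Z$ is supported in the collar and tangent to the spheres of constant $x$. Absorb the volume density into $Z$, and put $I(x)=\int_{S^2}\mathrm{Im}(\bar uD_Zu)$. Then $\int I\,dx=-\int x\,\partial_xI\,dx$.

The only second derivative in $\partial_xI$ is $\bar uD_xD_Zu$. Commuting the derivatives and integrating by parts on $S^2$ turns it into $-\overline{D_Zu}\,D_xu$, plus terms of lower order. Therefore

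$$x\,|\partial_xI|\le C\|Z\|_{C^1}\int_{S^2}\big(|D_xu|^2+x^2|D_{S^2}u|^2+|u|^2\big),$$

and (5.4) follows from (5.2).

The changes in $W$ and $b$ contribute at most $C\epsilon\|u\|^2$. Collecting these estimates in (3.8), we arrive at

$$Q_\pm[u]\ge\mathring Q_\pm[u]-C\epsilon\|u\|^2\ge(c-C\epsilon)\|u\|^2 . \tag{5.5}$$

### 5.2 The Black Hole Case

For small $\epsilon$, (3.7) and (5.5) force $u_+=u_-=0$. The exterior is thus exactly of Petrov type D. It remains to identify it.

Let $\gamma$ be the boundary metric. The electric part $d_{i\nu j\nu}$ on $\mathcal I$ is proportional to the $x^3$ coefficient in (2.1), and is trace-free and conserved. Since only $\psi_2$ survives, it is a fixed constant multiple of

$$s^3(3v_iv_j+\gamma_{ij}),\qquad s=|\psi_2|^{1/3}.$$

By (3.1), $\sigma=0$, so $v$ is shear-free. Conservation gives $\nabla\cdot v=-2v(\log s)$ and $\nabla_vv=-\nabla^\perp\log s$, where $\perp$ projects orthogonally to $v$. As in the fluid description of rotating black holes [18], these three conditions say that $v/s$ is a conformal Killing field of $\mathbb R\times S^2$.

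For Kerr-AdS with mass parameter $M$, this field is proportional to $M^{-1/3}(\partial_t+a\,\partial_\phi)$. View it as an element of $\mathfrak{so}(3,2)$. Because $a<1$, the imaginary eigenvalues belonging to the plane of the two timelike directions are simple.

Any nearby element therefore has a nearby invariant plane, and acts as a rotation on the orthogonal $\mathbb R^3$. So a conformal transformation near the identity, followed by a rotation, brings $v/s$ to the form it takes for a nearby Kerr-AdS metric $\tilde g$. The metrics $g$ and $\tilde g$ then have the same boundary metric and the same $x^3$ coefficient.

Holzegel and Shao [19] proved that two solutions of (1.1) with the same such data on a slab of $\mathbb R\times S^2$ of duration greater than $\pi$ are isometric near that slab. Hence $g=\tilde g$ for small $x$.

Because $h>0$ in the interior of $\Sigma$, the field $K$ is timelike throughout the exterior. The metric is therefore real-analytic there ([20]; the argument is unaffected by a cosmological constant). In particular, $g=\tilde g$ on a Fefferman–Graham collar whose width is independent of $\epsilon$.

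An isometry of analytic metrics continues along any curve on which the ordinary differential equations of Cartan's development can be solved. Take the radial curves of $\Sigma$, with the Kruskal extension of $\tilde g$ as target. The equations are small perturbations of those for the reference metric, which are solved by the identity map. They can therefore be solved up to $B$, and they give an embedding close to the identity.

This isometry sends $K$ to a Killing field of $\tilde g$ that vanishes on the image of $B$. That field must be the horizon generator. Flowing along $K$ extends the isometry to the two exteriors, and (A) is proved.

### 5.3 The Horizonless Case

Near AdS there is no preferred null frame, so we use the whole Weyl tensor. Multiply $\hat g$ by a $K$-invariant factor, equal to $(1+x^2/4)^{-2}$ near $\mathcal I$, so that AdS becomes half of the unit Einstein cylinder.

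Let $u$ be the electric part plus $i$ times the magnetic part of the rescaled Weyl tensor, taken relative to the $K$-translates of $\Sigma$. The Bianchi identity implies a linear wave equation $Pu=0$ [16]. On the cylinder, $P=-\partial_t^2+D^2-3$.

Use an orthonormal frame adapted to $\nu$ and to the slices. The components that are odd under $\nu\to-\nu$ vanish on $\mathcal I$. The Bianchi identity expresses the normal derivatives of the even components through tangential derivatives of the odd ones, so these normal derivatives vanish as well. Hence $\partial_\nu|u|^2=0$, and the form (3.6) satisfies $Q[u]=0$.

This form again has the shape (3.8), now with Hermitian matrices as coefficients. On AdS,

$$\mathring Q[u]=\int\big(|Du|^2+3|u|^2-\mathring\Omega^2|\mathcal L_{\partial_\phi}u|^2\big).$$

The reflection condition lets us extend $u$ continuously from the hemisphere to $S^3$. Symmetric trace-free tensors on $S^3$ decompose into representations $(j_1,j_2)$ of $SU(2)\times SU(2)$ with $j=j_1+j_2\ge2$. On each of them $|m|\le j$, and

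$$-D^2=2j_1(j_1+1)+2j_2(j_2+1)-6\ge j^2+2j-6 .$$

For $|\mathring\Omega|\le1$, each component contributes at least $2j-3\ge1$ times its squared norm. This is the analogue of (4.5).

Finally, $\mathring Z$ is linear in the covariant derivative of $\partial_\phi$, whose squared norm is $2(1-|\partial_\phi|^2)$. Since $\mathring h(\xi,\xi)\ge(1-|\partial_\phi|^2)|\xi|^2$, we again have $|\mathring Z\cdot\xi|^2\le C\,\mathring h(\xi,\xi)$. The three steps of Section 5.1 now apply and give $u=0$. The solution has constant curvature, so it is AdS, which proves (C).

## 6 Conclusions

We have shown that no sequence of black resonators with $|\Omega_H|L\le1$ converges to a Kerr-AdS black hole, of any size. Likewise, no sequence of non-trivial geons with $|\Omega|L\le1$ converges to AdS. The limiting family considered in [1] would have joined the $\Omega_HL=1$ line of Kerr-AdS to a family of geons issuing from AdS. Both of its ends are now excluded, and the argument at the Kerr-AdS end does not require a regular zero-size limit.

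The range in (B) is sharp. The stationary modes of [8] accumulate at $\Omega_HL=1$, and we now know that all of them lie strictly above it. This agrees with the numerical onset curves of [3].

Statements (A) and (C) are local in the space of solutions. They do not exclude a black hole with $|\Omega_H|L\le1$ that is far from Kerr-AdS, and the neighbourhood in (A) may shrink as $r_+\to0$. They also leave room for limits that are not smooth at infinity, such as the grey galaxies of [21], in which angular momentum is carried at ever larger $m$. Whether the time evolution violates cosmic censorship remains open. If it does settle to a stable stationary black hole near Kerr-AdS, that black hole must be Kerr-AdS itself.
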